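\documentclass[11pt]{article}
\usepackage[margin=1.2in]{geometry}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{coroll}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defin}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\renewcommand{\labelenumi}{(\roman{enumi})}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newc{}
\newcommand{\C}{\mathbb{C}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cJ}{\mathcal{J}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\wt}{\widetilde}
\newcommand{\wh}{\widehat}
\newcommand{\w}{\omega}
\DeclareMathOperator{\Cont}{Cont}
\DeclareMathOperator{\Ham}{Ham}
\DeclareMathOperator{\id}{id}
\DeclareMathOperator{\Rea}{Re}

\begin{document}

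\title{Quasi-morphisms on contactomorphism groups of aspherical three-manifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the universal cover of the contactomorphism group carries a monotone homogeneous quasi-morphism for every prequantization of a closed surface of genus at least two. The same then holds for every closed contact three-manifold with a periodic Reeb flow over a hyperbolic orbifold. We also show that, on an arbitrary closed contact manifold, such a quasi-morphism exists exactly when the Reeb flow obeys a Milnor--Wood inequality for the Eliashberg--Polterovich order. For our manifolds the inequality comes from a symmetry of order three on the moduli space of a canonical curve in a symplectic six-manifold.
\end{abstract}

\section{Introduction and results}

\subsection{Quasi-morphisms on contactomorphism groups}

A real function $\mu$ on a group is a \textbf{quasi-morphism} when its \textbf{defect}
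$$
D(\mu)=\sup_{a,b}|\mu(ab)-\mu(a)-\mu(b)|
$$
is finite, and it is \textbf{homogeneous} when $\mu(a^n)=n\mu(a)$ for all $n\in\Z$. Below, quasi-morphisms are always homogeneous and not identically zero. They are therefore class functions, and they are additive on commuting elements \cite{Cal}.

Let $(V,\xi=\ker\alpha)$ be a closed connected contact manifold, and let $\wt\Cont_0(V)$ be the universal cover of the identity component of its contactomorphism group. A Hamiltonian $H\colon[0,1]\times V\to\R$ generates the contact isotopy $\phi_H^t$ whose velocity $X_t$ has $\alpha(X_t)=H_t$. We denote its class by $\wt\phi_H\in\wt\Cont_0(V)$. For a constant $T$, the element $\wt\phi_T$ is the Reeb flow run for time $T$.

Eliashberg and Polterovich \cite{EP00} set $a\preceq b$ if $a^{-1}b=\wt\phi_H$ for some $H\geq0$. This relation is transitive and bi-invariant, and $V$ is \textbf{orderable} if it is a partial order. If $(\phi_H^t)^*\alpha=e^{f_t}\alpha$, then
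\begin{equation}\label{e:difference}
(\phi_H^t)^{-1}\phi_K^t\quad\text{is generated by}\quad e^{-f_t}\cdot\big((K_t-H_t)\circ\phi_H^t\big).
\end{equation}
Hence $H\leq K$ implies $\wt\phi_H\preceq\wt\phi_K$, and every element lies between $\wt\phi_{-T}$ and $\wt\phi_T$ for large $T$.

\begin{defin}[\cite{BZ}]
A quasi-morphism $\mu$ on $\wt\Cont_0(V)$ is \textbf{monotone} if it preserves $\preceq$. It is \textbf{$C^0$-continuous} if $H\mapsto\mu(\wt\phi_H)$ is continuous in the uniform norm.
\end{defin}

\subsubsection{Earlier constructions}

The model example is the rotation number on the circle. Givental's asymptotic nonlinear Maslov index \cite{Giv,Ben} is a monotone quasi-morphism for real projective space. Borman and Zapolsky \cite{BZ} pushed it through contact reduction to prequantizations of even monotone toric manifolds. Zapolsky \cite{Zap} treated prequantizations of Grassmannians of $2$-planes, and Granja, Karshon, Pabiniak and Sandon \cite{GKPS} treated lens spaces. In the opposite direction, there are no quasi-morphisms for the standard spheres of dimension at least three \cite{FPR}, or for open books with flexible pages \cite{CoM}.

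Apart from the circle, all these examples have finite fundamental group, and their Reeb orbits are parametrized by a Fano manifold or orbifold. This matches the Hamiltonian construction of Entov and Polterovich \cite{EP03}, which depends on holomorphic spheres. Our purpose is to show that contact quasi-morphisms also exist in negative curvature.

\subsubsection{Quasi-morphisms for prequantizations of hyperbolic surfaces}

A \textbf{prequantization} of a closed surface $\Sigma$ with an area form $\w$ is a principal $\R/\Z$-bundle $\pi\colon V\to\Sigma$ with a connection form $\alpha$ such that $d\alpha=\pi^*\w$. The form $\alpha$ is contact, and its Reeb flow is the circle action. The \textbf{degree} of $V$ is the positive integer $\int_\Sigma\w$. Here is the main result.

\begin{thm}\label{t:main}
Let $(V,\alpha)$ be a prequantization of degree $k\geq1$ of a closed surface of genus $g\geq2$. Then there is a monotone, $C^0$-continuous quasi-morphism
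$$
\mu\colon\wt\Cont_0(V)\to\R
$$
with $\mu(\wt\phi_1)=1$ and $D(\mu)\leq600(g+k)$.
\end{thm}

\begin{coroll}\label{c:Seifert}
Suppose a closed contact three-manifold $V$ has a periodic Reeb flow whose orbit space is an orbifold of negative Euler characteristic. Then $\wt\Cont_0(V)$ carries a monotone, $C^0$-continuous quasi-morphism.
\end{coroll}

The corollary applies to the link of $x^p+y^q+z^r=0$ whenever $\frac1p+\frac1q+\frac1r<1$ \cite{Mil}, and hence to infinitely many homology spheres. To our knowledge these are the first aspherical contact manifolds of dimension greater than one for which a monotone quasi-morphism is known to exist.

\begin{rem}
If the orbit space has positive Euler characteristic, then $V$ is a finite quotient of the standard $S^3$, see \cite{Gei}. The sphere has no monotone quasi-morphism \cite{EKP}, while every proper quotient is covered by a lens space and inherits one from \cite{GKPS}. Among three-manifolds with a periodic Reeb flow, only the case of Euler characteristic zero is left. Our method does not reach it.
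\end{rem}

\subsection{Orderability and a Milnor--Wood inequality}

A manifold with a monotone quasi-morphism is orderable. Borman and Zapolsky point out that the converse is poorly understood \cite[Section 1.5.1]{BZ}. The next theorem says exactly what has to be added to orderability. Write $\cC_h\subset\wt\Cont_0(V)$ for the set of products of $h$ commutators, with $\cC_0=\{\id\}$.

\begin{thm}\label{t:criterion}
For a closed contact manifold $(V,\alpha)$ of any dimension, the following are equivalent.
\begin{enumerate}
\item There is a monotone quasi-morphism on $\wt\Cont_0(V)$.
\item There is $\kappa>0$ such that for all integers $T$ and $h\geq1$,
\begin{equation}\label{e:MW}
\wt\phi_T\preceq c\ \text{ for some }c\in\cC_h\quad\Longrightarrow\quad T\leq\kappa h.
\end{equation}
\end{enumerate}
When (ii) holds, one can take $\mu(\wt\phi_1)=1$ and $D(\mu)\leq\kappa$.
\end{thm}

This is an ordered variant of Bavard duality \cite{Bav,Cal}, and we prove it in Section~\ref{s:general}. The case $h=0$ of \eqref{e:MW} is the criterion for orderability in \cite{EP00}. For the circle, \eqref{e:MW} is a form of the Milnor--Wood inequality. Most of our work goes into the following statement.

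\begin{thm}\label{t:MW}
A prequantization of degree $k$ of a closed surface of genus $g\geq2$ satisfies \eqref{e:MW} with $\kappa=600(g+k)$.
\end{thm}

In particular, for such a $V$ the element $\wt\phi_T$ has commutator length at least $|T|/\kappa$, so $\wt\Cont_0(V)$ is not uniformly perfect. Equivalently, consider a flat $\Cont_0(V)$-bundle over a surface of genus $h$ that is clutched by $T$ turns of the Reeb flow. Then $|T|\leq\kappa h$. For homeomorphism groups of Seifert manifolds, by contrast, the corresponding Euler class is unbounded by a theorem of Mann \cite{Mann}.

Two further properties follow from monotonicity alone.

\begin{prop}\label{p:automatic}
Let $\mu$ be a monotone quasi-morphism on $\wt\Cont_0(V)$.
\begin{enumerate}
\item $\mu$ is $C^0$-continuous.
\item $\mu(\wt\phi_H)=0$ if $H$ has compact support in an open set contactomorphic to the standard $\R^{2n+1}$ or $\R^{2n}\times S^1$.
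\end{enumerate}
\end{prop}

\begin{rem}
The quasi-morphism in Theorem~\ref{t:main} comes from the Hahn--Banach theorem, and we have no formula for it. We do not know whether it can be chosen to vanish on all displaceable sets, as the quasi-morphisms of \cite{BZ} do. Item (ii) does apply to the preimage of an open disc of area one in $\Sigma$, by \cite[Proposition 1.24]{EKP}. So $\mu$ induces a non-zero stable quasi-morphism on $\wt\Ham(\Sigma)$, by \cite[Section 1.3]{BZ}. Since the quantum homology of $\Sigma$ has no field summand, $\mu$ cannot be a lift of the construction in \cite{EP03}.
\end{rem}

\subsection{Contact fibrations and canonical curves}

Theorem~\ref{t:MW} will follow from an obstruction to certain contact structures in dimension five. Let $\Sigma$ and $B$ be closed surfaces with area forms $\w_\Sigma$ and $\w_B$ of total area one. We omit pull-backs from the notation. Let $Y\to\Sigma\times B$ be a principal $\R/\Z$-bundle with a connection form $\theta$ such that
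\begin{equation}\label{e:Y}
d\theta=k\,\w_\Sigma-T\,\w_B,\qquad k\geq1.
\end{equation}
The fibers of $Y\to B$ are prequantizations of $\Sigma$. We orient $Y$ by $\theta\wedge\w_\Sigma\wedge\w_B$.

\begin{defin}
A $1$-form $\beta$ on $Y$ is \textbf{fat} if it agrees with $\theta$ on each fiber of $Y\to B$ and satisfies $\beta\wedge(d\beta)^2>0$.
\end{defin}

The terminology follows \cite{Ler}. When $T<0$, the form $\theta$ itself is fat. The next theorem limits how far one can go with the other sign.

\begin{thm}\label{t:obstruction}
Let $\Sigma$ and $B$ have genera $g\geq2$ and $h\geq2$, with $h\not\equiv1\pmod3$. Let $\tau\colon Y\to Y$ be the action of $\frac13\in\R/\Z$. If $Y$ carries a $\tau$-invariant fat form, then
$$
T<(32g+8k)(h-1).
$$
\end{thm}

Here is an outline of the proof, which is given in Section~\ref{s:obstruction}. The line bundle associated with $Y$ is a convex symplectic six-manifold, on which $\tau$ acts with fixed locus $\Sigma\times B$. Constant sections of $\Sigma\times B\to B$ have negative index, so we use a canonical curve $C\subset\Sigma\times B$ instead. It is rigid in $\Sigma\times B$, but for large $T$ it moves in the normal direction. Convexity confines its deformations to a compact set. They form a pseudocycle on which $\tau$ has exactly one fixed point, and this is impossible.

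Several ingredients are borrowed. Giroux \cite{Gir} proved the Milnor--Wood inequality for contact structures transverse to a circle fibration. Entov \cite{Ent} bounded commutator length in Hamiltonian groups by using holomorphic sections of fibrations over surfaces. Cyclic symmetry was applied to orderability by Sandon \cite{San}. Recently Cant, Kilgore and Zhang \cite{CKZ} used equivariant Floer cohomology of fillings with fixed points to prove orderability and to define an analogue of Givental's index. The role of the canonical curve goes back to Taubes \cite{Tau}, and the almost complex structure that isolates it is that of Lee and Parker \cite{LP}. The last step is the classical argument of Conner and Floyd \cite{CF}.

\section{Proof of the main theorem}

In Section~\ref{s:fat} we turn an inequality in $\wt\Cont_0(V)$ into a fat form. In Section~\ref{s:apply} we deduce Theorems~\ref{t:MW} and~\ref{t:main} from the results proved in Sections~\ref{s:obstruction} and~\ref{s:general}.

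\subsection{Constructing the contact fibration}\label{s:fat}

Let $(V,\alpha)$ be a prequantization of $\Sigma$ and let $S$ be an oriented surface. Consider forms $\beta=\alpha+H$ on $V\times S$, where $H$ is a $1$-form on $S$ with values in $C^\infty(V)$. We again call $\beta$ fat if $\beta\wedge(d\beta)^2>0$. We need three elementary facts.
\begin{itemize}
\item[(a)] If $H=f\,dt$ in oriented coordinates $(s,t)$, then
$$
\beta\wedge(d\beta)^2=2\,\partial_sf\;\alpha\wedge d\alpha\wedge ds\wedge dt,
$$
so $\beta$ is fat exactly when $\partial_sf>0$. If $H$ is an ordinary $1$-form on $S$, then $\beta$ is fat exactly when $dH>0$.
\item[(b)] A smooth map $\psi\colon S\to\Cont_0(V)$ acts on $V\times S$ by $(x,b)\mapsto(\psi_b(x),b)$. It carries $\beta$ to a positive multiple of a form of the same type, and it preserves fatness. We call this a \textbf{change of gauge}.
\item[(c)] The map $(x,t)\mapsto(\phi_K^t(x),t)$ pulls $\alpha-K_t\,dt$ back to a positive multiple of $\alpha$.
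\end{itemize}

\begin{lemma}\label{l:fat}
Let $V$ have degree $k$, and suppose $\wt\phi_{T+1}\preceq c$, where $T\in\Z$ and $c\in\cC_h$. Then, for $B$ of genus $h$, there is a bundle $(Y,\theta)$ as in \eqref{e:Y} that carries a fat form.
\end{lemma}

\begin{proof}
Let $B_0$ be a disc with $2h$ bands attached so that the result has genus $h$ and one boundary circle. Give each band oriented coordinates $(s,t)\in[-1,1]\times[0,1]$. On the $i$-th band put $H=-K^i_t\,dt$, where $K^i$ is a Hamiltonian supported in $\frac13\leq t\leq\frac23$, and put $H=0$ on the disc.

Parametrize $\partial B_0$ positively by $t\in\R/\Z$ and write $H=-K_t\,dt$ there. The boundary passes along each band once in each direction, so $\wt\phi_K$ is a product of $h$ commutators in the elements $\wt\phi_{K^i}^{\pm1}$. We choose the $K^i$ so that $\wt\phi_K=c$.

Take a primitive $\lambda$ of an area form on $B_0$ that equals $ds\wedge dt$ on the bands. After adding an exact form, we may assume $\lambda=s\,dt$ near the middle third of each band. By (a), the form $\alpha+H+\epsilon\lambda$ is fat for every $\epsilon>0$. Over $\partial B_0$ it equals $\alpha-K^\epsilon_t\,dt$, and $K^\epsilon\to K$ as $\epsilon\to0$. For small $\epsilon$, formula \eqref{e:difference} gives
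$$
\wt\phi_{K^\epsilon}\succeq c\,\wt\phi_{-1/2}\succeq\wt\phi_{T+1/2}.
$$
So $\wt\phi_{K^\epsilon}=\wt\phi_{T+1/2}\,\wt\phi_P$, where $P\geq0$ vanishes for $t$ near $0$ and $1$. It follows that $\wt\phi_{K^\epsilon}=\wt\phi_{K'}$ for a smooth $1$-periodic Hamiltonian $K'>T$.

Use oriented collar coordinates $(s,t)\in(-\delta,0]\times\R/\Z$ at $\partial B_0$. We change gauge twice. First, by applying (c) along the lines $t=\mathrm{const}$, we remove the $ds$-component near $\partial B_0$ with a change of gauge that is the identity over $\partial B_0$. Second, near $\partial B_0$ we apply the loop $\phi_{K'}^t(\phi^t_{K^\epsilon})^{-1}$, independently of $s$. This loop is contractible, so both changes extend over $B_0$. We obtain a fat form on $V\times B_0$ that near the boundary is
$$
\alpha+f\,dt,\qquad\text{with}\quad\partial_sf>0\quad\text{and}\quad f|_{s=0}=-K'<-T.
$$

Attach the annulus $[0,1)\times\R/\Z$ to $B_0$. Extend $f$ over it so that $\partial_sf>0$ everywhere and $f=s-1-T$ for $s$ near $1$. For such $s$, the map
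$$
(x,s,t)\mapsto(\phi_1^{-Tt}(x),s,t)
$$
pulls $\alpha+(s-1)\,dt$ back to our form. Regard $\sqrt{1-s}$ and $-t$ as polar coordinates on a small disc $D^2$. Then $\alpha+(s-1)\,dt$ is smooth and fat on $V\times D^2$. Gluing in $V\times D^2$ by the map above gives a closed manifold $Y$ with a fat form.

The gluing map commutes with the circle action, so $Y$ is a principal circle bundle over $\Sigma\times B$. Away from the center of $D^2$, it has a connection form $\alpha+\lambda'$, where $\lambda'$ is any $1$-form on the punctured surface that equals $(s-1-T)\,dt$ near the puncture. By Stokes' theorem $\int d\lambda'=-T$. Adding a $1$-form pulled back from $B$ yields a connection form $\theta$ satisfying \eqref{e:Y}.
\end{proof}

\subsection{Applying Theorem~\ref{t:obstruction} to prove Theorem~\ref{t:main}}\label{s:apply}

Let $\wh V\to V$ be a finite covering, equipped with the pulled-back contact form. Lifting isotopies defines a homomorphism
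\begin{equation}\label{e:lift}
\wt\Cont_0(V)\to\wt\Cont_0(\wh V)
\end{equation}
that preserves $\preceq$ and sends $\wt\phi_T$ to $\wt\phi_T$.

\begin{proof}[Proof of Theorem~\ref{t:MW}]
Suppose $\wt\phi_T\preceq c$ with $c\in\cC_h$. Pull $V$ back to a connected three-fold cover $\wh\Sigma\to\Sigma$. This gives a prequantization $\wh V$ of degree $3k$ over a surface of genus $3g-2$. Choose $h'\in\{h+1,h+2\}$ with $h'\not\equiv1\pmod3$, and put $T'=\lfloor(T-1)/3\rfloor$. By \eqref{e:lift}, the element $\wt\phi_{3T'+1}$ is bounded above by a product of $h'$ commutators in $\wt\Cont_0(\wh V)$.

Lemma~\ref{l:fat} provides a fat form on a circle bundle over $\wh\Sigma\times B$ with curvature $3k\,\w_{\wh\Sigma}-3T'\w_B$, where $B$ has genus $h'$. The cohomology of $\wh\Sigma\times B$ has no torsion, so the Euler class is divisible by $3$. Hence this bundle is the quotient $Y/\langle\tau\rangle$ of a circle bundle $Y$.

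Pull the connection form and the fat form back to $Y$ and divide both by $3$. The result is a connection form with curvature $k\,\w_{\wh\Sigma}-T'\w_B$ and a $\tau$-invariant fat form. Theorem~\ref{t:obstruction} gives $T'+1\leq(96g+8k)(h'-1)$. Since $T\leq3(T'+1)$ and $h'-1\leq2h$, we conclude that $T\leq600(g+k)h$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{t:main} and Corollary~\ref{c:Seifert}]
The theorem follows from Theorems~\ref{t:criterion} and~\ref{t:MW} together with Proposition~\ref{p:automatic}(i).

For the corollary, note that a closed oriented hyperbolic orbifold is finitely covered by a surface of genus at least two. The corresponding finite cover of $V$ is a prequantization once the contact form is rescaled by a constant. Compose its quasi-morphism with \eqref{e:lift}. The result is monotone, and it is non-zero on the Reeb flow.
\end{proof}

\section{Proof of the obstruction theorem for fat forms}\label{s:obstruction}

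We now prove Theorem~\ref{t:obstruction}. Throughout this section $\beta$ is a $\tau$-invariant fat form on $Y$, and we assume, in order to reach a contradiction, that
\begin{equation}\label{e:large}
T\geq(32g+8k)(h-1).
\end{equation}
A \textbf{curve} means an unparametrized simple pseudoholomorphic curve with closed, connected, smooth domain. It is determined by its image, and its genus is that of its domain.

\subsection{Preliminary lemmas}

\subsubsection{The symplectic filling}

Put $Z=\Sigma\times B$, and let $N\to Z$ be the Hermitian line bundle whose unit circle bundle is $Y$. Then
$$
c_1(N)=-k[\w_\Sigma]+T[\w_B].
$$
Let $E$ be the total space of $N$, and view $Z$ as the zero section. The map $\tau$ acts on $E$ as multiplication by $\zeta=e^{2\pi i/3}$, with fixed locus $Z$. Define $s\colon E\to[1,\infty)$ by $s(v)=1+|v|^2$. Choose a function $\chi(s)$ that vanishes near $s=1$ and equals $1$ for $s\geq2$, and set
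$$
\Omega=\Omega_0+\Lambda\w_B,\qquad\Omega_0=d\big(s\theta+s\chi(s)(\beta-\theta)\big).
$$
These closed, $\tau$-invariant forms extend smoothly over $Z$, and
\begin{equation}\label{e:OmegaZ}
\Omega|_Z=k\,\w_\Sigma+(\Lambda-T)\,\w_B.
\end{equation}

On each fiber of $E\to B$, the form $\Omega_0$ restricts to the symplectic form $d(s\theta)$. Hence $\Omega_0^2\wedge\w_B>0$. For $s\geq2$ we also have $\Omega_0^3>0$, because there $\Omega_0=d(s\beta)$ and $\beta$ is fat. Since
$$
\Omega^3=\Omega_0^3+3\Lambda\,\Omega_0^2\wedge\w_B,
$$
we can fix $\Lambda>T$ so large that $\Omega$ is symplectic on all of $E$.

Let $J_Z$ be an almost complex structure on $Z$ tamed by \eqref{e:OmegaZ}; it will be specified in Section~\ref{s:canonical}. Near $Z$, extend it to $E$ by using the connection $\theta$ and the complex structure of $N$. This extension is $\tau$-invariant, and it is tame in a neighborhood of $Z$.

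For large $s$, take a $\tau$-invariant structure that is invariant under dilation of $s$, sends $s\partial_s$ to the Reeb field of $\beta$, and restricts to a $d\beta$-compatible complex structure on $\ker\beta$. In the associated cylindrical metric, $\Omega_0(v,Jv)=s|v|^2$, while $\w_B$ is bounded. So this structure is tame on $\{s\geq s_0\}$ for some $s_0>2$.

Let $\cJ$ be the space of $\tau$-invariant, $\Omega$-tame almost complex structures on $E$ that take these values on $TE|_Z$ and over $\{s\geq s_0\}$. It is non-empty, because $\tau$ acts freely off $Z$ and the tame structures at a point form a contractible space. For every $J\in\cJ$ the submanifold $Z$ is almost complex.

\begin{lemma}\label{l:max}
For $J\in\cJ$, every curve lies in $\{s\leq s_0\}$ and meets $\{s<s_0\}$.
\end{lemma}

\begin{proof}
On $\{s\geq s_0\}$ we have $-d(ds\circ J)=d(s\beta)$, so $s$ is subharmonic along the part of a curve that lies there. If either assertion failed, the strong maximum principle would make $s$ constant along the curve. Then $d(s\beta)$ would vanish on the curve, which is impossible.
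\end{proof}

Thus Gromov compactness applies to curves of bounded genus and area in $E$. For a curve $A$, write
$$
d(A)=\int_A\w_B,\qquad m(A)=\int_A\w_\Sigma
$$
for the degrees of its projections to $B$ and to $\Sigma$. With $c_1=c_1(TE)=c_1(TZ)+c_1(N)$, we have
\begin{equation}\label{e:c1}
c_1(A)=(T-2h+2)\,d(A)-(2g-2+k)\,m(A).
\end{equation}
Since $E$ has dimension six, the Fredholm index of $A$ is $2c_1(A)$, whatever its genus.

\subsubsection{The canonical curve}\label{s:canonical}

Give $Z$ a product complex structure $J_0$ for which \eqref{e:OmegaZ} is K\"ahler. Since $g,h\geq2$, the canonical bundle $K_Z$ is ample and has no base points. By Bertini's theorem there is a holomorphic $2$-form $\eta$ that vanishes transversally along a smooth connected curve $C$. Its degrees and genus are
\begin{equation}\label{e:C}
d(C)=2g-2,\qquad m(C)=2h-2,\qquad G=K_Z^2+1=8(g-1)(h-1)+1.
\end{equation}
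In particular $G\geq9$. A curve in $E$ is \textbf{admissible} if its genus is at most $G$ and its $\Omega$-area is at most that of $C$.

Following \cite{LP}, use the K\"ahler metric to define an endomorphism $I$ of $TZ$ by $\langle Iv,w\rangle=\Rea\eta(v,w)$. It is skew-adjoint and anticommutes with $J_0$. With a suitable normalization of the norm of $\eta$, it satisfies $I^2=-|\eta|^2$. For $\epsilon>0$ put
$$
J_Z=\frac{J_0+\epsilon I}{\sqrt{1+\epsilon^2|\eta|^2}}.
$$
This almost complex structure agrees with $J_0$ along $C$. As $\langle J_0v,Iv\rangle=0$, we have
\begin{equation}\label{e:LP}
\Omega(v,J_Zv)=\frac{|v|^2}{\sqrt{1+\epsilon^2|\eta|^2}},\qquad
\Rea\eta(v,J_Zv)=\frac{\epsilon|\eta|^2|v|^2}{\sqrt{1+\epsilon^2|\eta|^2}}.
\end{equation}
So $J_Z$ is tame.

\begin{lemma}\label{l:canonical}
If $\epsilon$ is small enough, then the following hold for every $J\in\cJ$.
\begin{enumerate}
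\item The only admissible curve contained in $Z$ is $C$.
\item The curve $C$ is Fredholm regular in $E$, and $n:=c_1(C)$ is positive.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose (i) fails. Then there are admissible curves $A_j\neq C$ in $Z$ for a sequence $\epsilon_j\to0$. By Gromov compactness, after passing to a subsequence their homology class is represented by a $J_0$-holomorphic stable map. Hence $\int_{A_j}\Rea\eta=0$. By \eqref{e:LP}, $\eta$ vanishes on $A_j$, so $A_j=C$. This is a contradiction.

For (ii), we must show that the normal Cauchy--Riemann operator of $C$ in $E$ is onto. This operator commutes with $\tau$. It therefore splits as the normal operator of $C$ in $(Z,J_Z)$ plus a Cauchy--Riemann operator on the line bundle $N|_C$. By \eqref{e:large} and \eqref{e:C},
$$
\deg N|_C=(2g-2)T-k(2h-2)>2G-2.
$$
So the second summand is onto \cite{HLS}, and $n=\deg N|_C+1-G>0$.

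The normal bundle of $C$ in $Z$ has degree $K_Z^2=G-1$, so the first summand has index zero. It remains to see that it is injective. An element of its kernel is the normal part of a vector field $X$ along $C$ with the following property. There are deformations $u_t\colon C\to Z$ of the inclusion and $j_t$ of the complex structure of $C$ such that $\partial_tu_t|_{t=0}=X$ and
$$
du_t\circ j_t=J_Z\circ du_t+O(t^2).
$$
We have $\eta\circ u_t=t\,\nabla_X\eta+O(t^2)$. For a unit tangent vector $v$ of $C$, formula \eqref{e:LP} then gives
$$
(u_t^*\Rea\eta)(v,j_tv)=\epsilon t^2|\nabla_X\eta|^2+O(t^3).
$$
But $\int_Cu_t^*\Rea\eta=0$ for every $t$, because $\Rea\eta$ is closed. Hence $\nabla_X\eta=0$. Since $\eta$ vanishes transversally, $X$ is tangent to $C$, and its normal part is zero.
\end{proof}

We fix such an $\epsilon$ from now on.

\subsubsection{Curves outside the fixed locus}

Let $A$ be a curve that is not contained in $Z$. We call it \textbf{symmetric} if $\tau(A)=A$, and \textbf{free} otherwise. If $u\colon S\to E$ parametrizes a symmetric curve, then $\tau\circ u=u\circ\sigma$ for an automorphism $\sigma$ of $S$ of order three.

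\begin{lemma}\label{l:numerics}
Let $J\in\cJ$, and let $A$ be an admissible curve that is not contained in $Z$. Then $d(A)\geq1$ and $c_1(A)\geq2G$. If $A$ is symmetric, then $3$ divides $m(A)$.
\end{lemma}

\begin{proof}
Positivity of intersections with the almost complex hypersurface $Z$ \cite[Section 7]{CiM} gives $T\,d(A)-k\,m(A)\geq0$. Together with \eqref{e:OmegaZ}, this yields
$$
0<\int_A\Omega=k\,m(A)+(\Lambda-T)\,d(A)\leq\Lambda\,d(A),
$$
so $d(A)\geq1$.

The domain of $A$ has genus at most $G$. Kneser's bound for the degree of a map between surfaces therefore gives
$$
|m(A)|\leq\frac{G-1}{g-1}=8(h-1).
$$
Substituting this and \eqref{e:large} into \eqref{e:c1}, we find $c_1(A)\geq(16g+14)(h-1)\geq2G$.

Finally, the projection $E\to\Sigma$ is $\tau$-invariant. For a symmetric curve, the map $S\to\Sigma$ thus factors through the three-fold branched cover $S\to S/\langle\sigma\rangle$.
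\end{proof}

We say that a set of curves, or of tuples of curves, has \textbf{dimension at most $j$} if it is covered by countably many smooth families, each parametrized by a manifold of dimension at most $j$.

\begin{lemma}\label{l:generic}
There is $J\in\cJ$ for which the following hold for admissible curves in any given homology classes.
\begin{enumerate}
\item Every free curve $A$ is Fredholm regular. In particular such curves have dimension at most $2c_1(A)$.
\item The free curves $A$ that are not embedded have dimension at most $2c_1(A)-2$.
\item The intersecting pairs $(A,A')$ of free curves that lie in different $\tau$-orbits have dimension at most $2c_1(A)+2c_1(A')-2$.
\item The symmetric curves $A$ have dimension at most $2c_1(A)-2$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $U=\{1<s<s_0\}$. On this set $\tau$ acts freely, and $J$ is subject to no constraint other than tameness and invariance. By Lemma~\ref{l:max}, every curve that is not contained in $Z$ meets $U$.

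Let $u$ parametrize a free curve $A$. Distinct curves meet in a countable set. So there is an injective point $x$ such that $u(x)$ lies in $U$, but not on $\tau(A)$ or $\tau^2(A)$. In case (iii) we may also require that $u(x)$ lies on no curve in the orbit of $A'$.

A variation of $J$ supported in a small ball around $u(x)$ extends to an invariant variation by transport with $\tau$. The two extra copies of the ball miss $A$ and $A'$. Hence invariant variations produce every $(0,1)$-form supported near $x$ in the linearized equation for $u$, and they change nothing else along $A$ or $A'$.

This is the only way in which variations of $J$ enter the standard transversality proofs. These show that the universal moduli space is smooth. They also show that it is transverse to conditions on the values of the curves at finitely many points \cite[Sections 3.2 and 3.4]{MS}, and to the condition that the derivative vanish at a point \cite{OZ}, \cite[Appendix A]{Wen}. The Sard--Smale theorem now gives (i). A double point, or an intersection of two curves, adds four parameters and imposes six conditions. A critical point adds two parameters and imposes six conditions. This gives (ii) and (iii).

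For (iv), fix one of the countably many topological types of $(S,\sigma)$. Consider $\sigma$-invariant complex structures on $S$ and equivariant simple maps $u$. The relevant linearized operator acts on invariant sections. By unique continuation, a non-zero invariant element of its cokernel is non-zero at some injective point $x$ with $u(x)\in U$. The preimage of the $\tau$-orbit of $u(x)$ is the $\sigma$-orbit of $x$. So a suitable variation of $J$ near $u(x)$, transported by $\tau$, pairs non-trivially with that element. For generic $J$, the equivariant curves therefore form a manifold whose dimension is the equivariant index.

To estimate this index, let $S/\langle\sigma\rangle$ have genus $G_0$ and let $\sigma$ have $b$ fixed points. The Riemann--Hurwitz formula gives $b\leq G+2$. The invariant complex structures contribute $3G_0-3+b$ complex parameters. Deform the linearized operator equivariantly to its complex linear part. The invariant sections of $u^*TE$ then become the sections of a rank three holomorphic bundle $\mathcal F$ over $S/\langle\sigma\rangle$. The pull-back of $\mathcal F$ is a subsheaf of full rank in $u^*TE$, so $3\deg\mathcal F\leq c_1(A)$. By Riemann--Roch, the complex dimension is
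$$
\deg\mathcal F+3(1-G_0)+(3G_0-3+b)\leq\tfrac13c_1(A)+G+2.
$$
This is at most $c_1(A)-1$, because $c_1(A)\geq2G$ and $G\geq9$.

Only countably many conditions on $J$ occur, so they can be met simultaneously.
\end{proof}

\subsection{Proof of Theorem~\ref{t:obstruction}}

Fix $J$ as in Lemma~\ref{l:generic}. Let $\cM$ be the moduli space of curves of genus $G$ in the homology class of $C$.

By hypothesis, $m(C)=2h-2$ is not divisible by $3$. Lemmas~\ref{l:canonical} and~\ref{l:numerics} then show that every element of $\cM$ other than $C$ is free. So all elements of $\cM$ are regular, and $\cM$ is a smooth manifold of dimension $2n>0$ with a canonical orientation. The map $\tau$ acts on $\cM$ smoothly and preserves this orientation. Its only fixed point is $C$.

Call a sequence in $\cM$ divergent if it has no subsequence that converges in $\cM$. A \textbf{degenerate cycle} is a limit, in the sense of currents, of a divergent sequence.

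\begin{lemma}\label{l:boundary}
No degenerate cycle is $\tau$-invariant. The degenerate cycles are covered by countably many smooth families of dimension at most $2n-2$.
\end{lemma}

\begin{proof}
After passing to a subsequence, a divergent sequence converges to a connected stable map of arithmetic genus $G$. The limit current is $\sum a_iA_i$, where the $A_i$ are distinct admissible curves with connected union and the $a_i$ are positive integers.

\textit{The limit is not one embedded curve of multiplicity one.} Suppose it is such a curve $A$. In a Hermitian metric, $J$-holomorphic curves in a compact set have uniformly bounded mean curvature, and their area measures converge along with their currents. By Allard's regularity theorem \cite{All}, the curves in our sequence are eventually $C^1$-small graphs over $A$. Compare \cite{DW}, where this exclusion of ghost components is studied in detail. Hence $A$ has genus $G$. A stable map of arithmetic genus $G$ with $A$ as a component, and with no other non-constant component, is $A$ itself. So the sequence converges in $\cM$, contrary to assumption.

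\textit{No component lies in $Z$.} By Lemma~\ref{l:canonical}, such a component would be $C$. Every component has $d(A_i)\geq1$, and $\sum a_id(A_i)=d(C)$. The limit would therefore be $C$ with multiplicity one, which we have just excluded.

\textit{The limit is not invariant.} In an invariant cycle, the free components come in orbits of three, with equal multiplicities and equal values of $m$. For each symmetric component, $m$ is divisible by $3$. So $3$ would divide $\sum a_im(A_i)=2h-2$, which it does not.

\textit{Dimension count.} We have $\sum a_ic_1(A_i)=n$, and every $c_1(A_i)$ is positive by Lemma~\ref{l:numerics}. Choose one representative from each $\tau$-orbit that occurs among the $A_i$. The cycle is determined by these representatives together with countably many discrete choices. We apply Lemma~\ref{l:generic} to the representatives.

If some $a_i$ exceeds $1$, or if two components lie in one orbit, then the Chern numbers of the representatives add up to at most $n-1$. Items (i) and (iv) then bound the dimension by $2n-2$. If some component is symmetric, item (iv) gives the same bound.

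In the remaining case, all components are free, lie in different orbits, and have multiplicity one. If there are at least two components, then two of them intersect, and item (iii) applies. If there is only one, then it is not embedded, and item (ii) applies.
\end{proof}

We also need the fact that pseudocycle bordism computes integral homology \cite{Zin}, in the following form. Let $W$ be an oriented $2n$-manifold with compact boundary, and let $f\colon W\to L$ be a smooth map to a manifold, with relatively compact image. Suppose the limit points of $f$ along divergent sequences in $W$ are covered by smooth images of countably many manifolds of dimension at most $2n-2$. Then
\begin{equation}\label{e:bordism}
f_*[\partial W]=0\quad\text{in }H_{2n-1}(L;\Z).
\end{equation}

\begin{proof}[Proof of Theorem~\ref{t:obstruction}]
Choose a closed $\tau$-invariant ball $\mathcal D\subset\cM$ centered at $C$, and put $\cM'=\cM\setminus\operatorname{Int}\mathcal D$. The closure $\mathcal K$ of $\cM'$ in the space of currents is compact. It consists of the curves in $\cM'$ and of degenerate cycles, so none of its elements is $\tau$-invariant.

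A real current that is not invariant has non-zero components in both non-trivial eigenspaces of $\tau$, since these two components are complex conjugate. It therefore pairs non-trivially with some complex $2$-form $\gamma$ such that $\tau^*\gamma=\zeta\gamma$. By compactness, there are finitely many such forms $\gamma_1,\dots,\gamma_q$ for which
$$
F(A)=\Big(\int_A\gamma_1,\dots,\int_A\gamma_q\Big)\in\C^q
$$
has no zero on $\mathcal K$. The map $F$ is continuous on $\mathcal K$, is smooth on every smooth family of cycles, and satisfies $F(\tau A)=\zeta F(A)$. It descends to a smooth map
$$
f\colon W=\cM'/\langle\tau\rangle\longrightarrow L=(\C^q\setminus\{0\})/\langle\zeta\rangle
$$
with relatively compact image. By Lemma~\ref{l:boundary}, the conclusion \eqref{e:bordism} holds for this $f$.

On the other hand, $\partial W$ is the quotient of the sphere $\partial\mathcal D\cong S^{2n-1}$ by a free action of $\Z_3$. Since $F$ is equivariant, the composition $\partial W\to L\to B\Z_3$ classifies the covering $\partial\mathcal D\to\partial W$. The classifying space $B\Z_3$ is obtained from $\partial W$ by attaching cells of dimension at least $2n$. Hence $[\partial W]$ maps to a generator of
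$$
H_{2n-1}(B\Z_3;\Z)=\Z_3.
$$
This contradicts \eqref{e:bordism}. So \eqref{e:large} is false, and the theorem is proved.
\end{proof}

\section{Proof of the existence criterion and the remaining properties}\label{s:general}

In this section $V$ is any closed contact manifold and $\cG=\wt\Cont_0(V)$.

\subsection{Proof of Theorem~\ref{t:criterion}}

\begin{proof}[Proof of Theorem~\ref{t:criterion}]
Let $\mu$ be a monotone quasi-morphism. Then $\mu(\wt\phi_1)>0$, since otherwise monotonicity would force $\mu$ to vanish identically. A homogeneous quasi-morphism is at most $D(\mu)$ on a commutator, so it is at most $2hD(\mu)$ on $\cC_h$. This gives \eqref{e:MW} for any positive $\kappa\geq2D(\mu)/\mu(\wt\phi_1)$.

Conversely, assume \eqref{e:MW}. It also holds for $h=0$: if $\wt\phi_T\preceq\id$, then $\wt\phi_{jT}\preceq\id\in\cC_1$ for every $j\geq1$, so $T\leq0$.

\textit{A subadditive function.} For $a\in\cG$ put
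$$
\ell(a)=\inf\{\,T+\kappa h\mid a\preceq\wt\phi_T\,c,\ \ T\in\Z,\ h\geq0,\ c\in\cC_h\,\}.
$$
The function $\ell$ is monotone, and \eqref{e:MW} gives $\ell(\wt\phi_T)=T$ for $T\in\Z$. Hence $\ell$ is finite. Each $\cC_h$ is invariant under conjugation and inversion, so
\begin{equation}\label{e:ell}
\ell(ab)\leq\ell(a)+\ell(b),\qquad|\ell(ac)-\ell(a)|\leq\kappa h\quad\text{for }c\in\cC_h.
\end{equation}

\textit{A sublinear functional.} Let $x=\sum_{i=1}^rn_i[a_i]$ be an element of the free abelian group on the set $\cG$, and put
$$
w_j(x)=a_1^{jn_1}\cdots a_r^{jn_r}.
$$
Exchanging two adjacent factors of a product changes it by one commutator. So another way of writing $x$ changes $w_j(x)$ by a number of commutators that does not depend on $j$. For the same reason, $w_{i+j}(x)$ and $w_i(x)w_j(x)$ differ by a bounded number of commutators.

By \eqref{e:ell}, the sequence $\ell(w_j(x))$ is subadditive up to a constant. It is bounded below by a linear function of $j$, because $w_j(x)\succeq\wt\phi_{-jM}$ for some integer $M$. Therefore
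$$
p(x)=\lim_{j\to\infty}\frac{\ell(w_j(x))}{j}
$$
exists, is finite, and depends only on $x$. It is subadditive, and $p(ix)=i\,p(x)$ for integers $i\geq0$. So $p$ extends to a sublinear functional on the rational vector space with basis $\cG$. The Hahn--Banach theorem gives a real-valued $\Q$-linear functional $\nu\leq p$. Define $\mu(a)=\nu([a])$.

\textit{Properties of $\mu$.} From the definition, $p(\pm([a^i]-i[a]))=0$ and $p(\pm[\wt\phi_1])=\pm1$. Hence $\mu$ is homogeneous and $\mu(\wt\phi_1)=1$. By induction on $j$ we have $a^jb^j(ab)^{-j}\in\cC_j$, so
$$
p\big(\pm([a]+[b]-[ab])\big)\leq\kappa.
$$
Thus $D(\mu)\leq\kappa$. If $a\succeq\id$, then $p(-[a])\leq0$, and so $\mu(a)\geq0$. Finally, if $a\preceq b$, then $a^{-j}b^j\succeq\id$ for all $j\geq1$. This gives $j\mu(b)-j\mu(a)\geq-\kappa$ for all $j$, so $\mu(a)\leq\mu(b)$.
\end{proof}

\subsection{Proof of Proposition~\ref{p:automatic}}

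\begin{proof}[Proof of Proposition~\ref{p:automatic}]
For (i), fix $H$ and an integer $j\geq1$. Represent $j$-th powers by concatenation and apply \eqref{e:difference}. If $K$ is uniformly close enough to $H$, then $\wt\phi_H^{-j}\wt\phi_K^{\,j}$ lies between $\wt\phi_{-1}$ and $\wt\phi_1$. For such $K$,
$$
|\mu(\wt\phi_K)-\mu(\wt\phi_H)|\leq\frac{\mu(\wt\phi_1)+D(\mu)}{j}.
$$
Since $j$ is arbitrary, (i) follows.

For (ii), put $a=\wt\phi_H$, and suppose first that the open set is $\R^{2n+1}$. On any compact subset, the contact dilation $(x,y,z)\mapsto(\delta x,\delta y,\delta^2z)$ agrees with an element of $\Cont_0(V)$. For a given $j$ and small enough $\delta$, this element conjugates $a^j$ to an element generated by a Hamiltonian of absolute value at most $1$. Hence $j|\mu(a)|\leq\mu(\wt\phi_1)$ for all $j$, and $\mu(a)=0$.

For $\R^{2n}\times S^1$ we use the displacement argument of \cite{Kot}. By fragmentation \cite{Ban}, we can write $a=a_1\cdots a_r$, where each $a_i$ is supported in a Darboux ball inside $\R^{2n}\times S^1$. Translations of $\R^{2n}$ lift to contactomorphisms. After cutting them off, we obtain any number $j$ of disjoint copies of a compact set containing all these supports.

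Let $b$ be the product of the $j$ resulting conjugates of $a$, and let $b_i$ be the product of the $j$ conjugates of $a_i$. Different copies commute, so
$$
b=b_1\cdots b_r,\qquad\mu(b)=j\mu(a),\qquad\mu(b_i)=j\mu(a_i)=0.
$$
Therefore $j|\mu(a)|\leq rD(\mu)$ for all $j$, and $\mu(a)=0$.
\end{proof}

\end{document}
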